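\documentclass[12pt,a4paper]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[english]{babel}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\dv}{\operatorname{div}_v}

\begin{document}
\title{On a stochastic Vlasov-Poisson system\\ in the energy class}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the 3D Vlasov-Poisson system with bounded initial data of finite
mass and energy. Uniqueness of its weak solutions is an open problem. We prove
that, under a random external electrostatic field, a global weak solution
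exists and is unique in law. The field is white in time and H\"older continuous
in space with a small exponent. Its intensity can be arbitrarily small, and it
formally preserves all the $L^p$ norms. No regularity and no further moments
are required of the data or of the solutions. Both the plasma case and the
gravitational case are covered.
\end{abstract}

\section{Introduction}
A collisionless plasma, or a cloud of stars, evolves according to the
Vlasov-Poisson system
\begin{equation}\label{VP}
\left\{
\begin{array}{l}
\dfrac{\partial f}{\partial t}+v\cdot\nabla_xf+E\cdot\nabla_vf=0\\[2mm]
E=-\gamma\nabla(-\Delta)^{-1}\rho,\qquad \rho=\int_{\R^3}f\,dv .
\end{array}
\right.
\end{equation}
Here $f=f(t,x,v)$ is the density of particles with position $x\in\R^3$ and
velocity $v\in\R^3$, and $E$ is the field they generate. We have $\gamma=1$ for
charges and $\gamma=-1$ for masses. The conservation laws of \eqref{VP} single
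out the initial data satisfying
\begin{equation}\label{data}
f_0\ge0,\qquad f_0\in L^\infty(\R^6),\qquad
\iint(1+|v|^2)f_0\,dx\,dv<\infty .
\end{equation}

For such data, global weak solutions go back to Arsen'ev \cite{Ars} (see also
\cite{HH}), but it is not known whether they are unique. For smooth and rapidly
decaying data the problem is globally well posed \cite{LP,Pf,Sch}. Loeper
\cite{Loe} proved uniqueness among solutions with bounded $\rho$, and this was
extended in \cite{Mio,HM,CISS} to densities whose $L^p$ norms grow slowly as
$p\to\infty$. These criteria need $\rho\in L^p$ for every finite $p$, whereas
\eqref{data} gives only $p\le5/3$. In the opposite direction, non-uniqueness
has recently been proved for a forced one dimensional system \cite{Iac}.

In this paper the particles are also subject to a random external field, and we
study the system
\begin{equation}\label{SVP}
\left\{
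\begin{array}{l}
df+[v\cdot\nabla_xf+E\cdot\nabla_vf]\,dt+\nabla_vf\circ dW=0\\[1mm]
E=-\gamma\nabla(-\Delta)^{-1}\rho,\qquad \rho=\int_{\R^3}f\,dv .
\end{array}
\right.
\end{equation}
The field $W=W(t,x)$ is curl free, Brownian in time and homogeneous in space,
with spectral density $\sigma^2(1+|k|^2)^{-3/2-\alpha}$. The differential is
the Stratonovich one, so that formally $f$ is still transported by a volume
preserving flow. There is no collision term.

We will prove that there is an absolute constant $\alpha_0>0$ with the
following property (Theorem \ref{main}). \emph{For $0<\alpha\le\alpha_0$, for
every $\sigma>0$ and every $f_0$ satisfying \eqref{data}, system \eqref{SVP}
has a bounded weak solution of finite mass and energy on any time interval, and
all such solutions have the same law.}

Random fields in kinetic equations have been considered before. Noise prevents
the collapse of point charges in dimension one \cite{DFV}, and it regularizes
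linear kinetic equations with a rough force \cite{FFPV}. The closest works on
\eqref{SVP} deal with fields which are regular in space: Bedrossian and
Papathanasiou \cite{BP} prove local well posedness for regular data, and
Flandoli and Luo \cite{FL} construct weak solutions on the torus. To our
knowledge, uniqueness in the class \eqref{data} was not known for any random
external field.

Our starting point is the idea used by Barbato, Bessaih and Ferrario \cite{BBF}
for the inviscid Leray-$\alpha$ model, and later in \cite{GL} for 2D fluid
models. If the noise enters the equation in the same way as the nonlinear
drift, a Girsanov transform turns the equation into a linear one. The linear
equation is then controlled through the closed system satisfied by its second
moments. For this the drift must lie in the Cameron-Martin space of the noise,
here $H^{3/2+\alpha}$. The energy bound gives only $E\in H^{7/10}$, and even the
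improved regularity proved below stays under $H^{3/2}$.

We therefore apply the transform to the system with the field truncated at
frequency $N$. Then we show that an arbitrary solution of \eqref{SVP} is close
to a solution of the truncated system, driven by a shifted noise. The shift is
the field generated by the \emph{difference} of the two solutions, and its
Cameron-Martin norm tends to zero. The proof of this fact rests on the second
moments of the linear equation, on an averaging estimate which gains half a
derivative, and on an estimate for pairs of particles which controls the large
velocities.

Several tools come from other works. Weak uniqueness by means of small Girsanov
shifts is due to Kulik and Scheutzow \cite{KS}, for delay equations. The fact
that rough transport noise is coercive in negative Sobolev norms was found by
Coghi and Maurelli \cite{CM} for the 2D Euler equations; see also
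\cite{GGM,BG}. Averaging lemmas \cite{GLPS} were proved by multiplier methods
in \cite{JLT,AL}. Our estimate for pairs uses the multiplier of \cite{LP2}, in
the interaction form of \cite{CKSTT}, and the splitting of velocities of
\cite{Pf,Sch}.

Section 2 contains the notation and some bounds at fixed time. In Section 3 we
describe the noise and write the system in It\^o form. Section 4 deals with the
linear model: existence, second moments, pathwise uniqueness and velocity
averages. The nonlinear model is treated in Section 5, which ends with the main
theorem. The compactness argument giving existence is in the Appendix.

\section{Functional setting}
We fix $T>0$ and $f_0$ satisfying \eqref{data}. We set
$\jb{v}=(1+|v|^2)^{1/2}$ and denote by $(\cdot,\cdot)$ the scalar product of
$L^2(\R^6)$. The Fourier transform in $x$ is
$\hat u(k)=\int e^{-ik\cdot x}u\,dx$. For $u=u(x,v)$ and $b=b(x)$ we write
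\[
\|u\|_*=\|\jb{v}u\|_{L^2(\R^6)},\qquad
\cE(u)=\iint\jb{v}^2|u|\,dx\,dv,\qquad |b|_A=\|\hat b\|_{L^1}.
\]
Notice that $\|b\|_\infty\le|b|_A$ and $\|u\|_*^2\le\|u\|_\infty\cE(u)$. The
density and the field associated with $u$ as in \eqref{VP} are $\rho[u]$ and
$E[u]$.

The constants hidden in $\lesssim$ and $\asymp$ may depend on
$\alpha,\sigma,T,f_0$ and on the bound $M$ below. They never depend on the
scale parameters $N,K,L,V,\lambda,\delta$.

Let $\chi$ be smooth, radial and nonincreasing, with $\chi(k)=1$ for
$|k|\le\frac12$ and $\chi(k)=0$ for $|k|\ge1$. The letters $N,\lambda$ range
over $1,2,4,\dots$, and $J_N$ is the Fourier multiplier $\chi(k/N)$. We put
$E_1=J_1E$ and $E_\lambda=(J_\lambda-J_{\lambda/2})E$ for $\lambda\ge2$.

Assume that $f\ge0$ and $\|f\|_\infty+\cE(f)\le M$, and let $\rho=\rho[f]$,
$E=E[f]$. Splitting into small and large velocities gives
$\int|v|^lf\,dv\lesssim(\int|v|^2f\,dv)^{(3+l)/5}$ for $0\le l\le2$. Thus
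$\rho$ is bounded in $L^1\cap L^{5/3}$ and $\int\jb{v}^{2/3}f\,dv$ is bounded
in $L^{15/11}$. By the Hardy-Littlewood-Sobolev and H\"older inequalities,
\begin{equation}\label{static}
\|\rho\|_{5/3}+\|E\|_3+\|E\|_{15/4}+\iint|E|\jb{v}^{2/3}f\,dx\,dv\lesssim1 .
\end{equation}
Since $|\hat E(k)|\le M/|k|$, we have $|E_1|_A\lesssim1$. For $\lambda\ge2$ the
map $\rho\mapsto E_\lambda$ is the convolution with $\lambda^2\psi(\lambda x)$,
for a fixed Schwartz function $\psi$. Hence
\begin{equation}\label{blocks}
|E_\lambda(x)|\lesssim\lambda^2\int\frac{\rho(y)\,dy}{\jb{\lambda(x-y)}^4},
\qquad
\|E_\lambda\|_r\lesssim\lambda^{\frac45-\frac3r}\quad(\tfrac53\le r\le\infty).
\end{equation}

Finally, we shall smooth in velocity by $H_\delta=e^{\delta\Delta_v}$,
$0<\delta\le1$. This operator commutes with multiplication by functions of $x$.
From the Gaussian kernel one reads that $\rho[H_\delta u]=\rho[u]$,
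$\cE(H_\delta u)\lesssim\cE(u)$ and, for $j=0,1,2$,
\begin{equation}\label{heat}
\begin{gathered}
\|D_v^jH_\delta u\|_*\lesssim\delta^{-j/2}\|u\|_*,\\
H_\delta(v\cdot\nabla_xu)=v\cdot\nabla_xH_\delta u+2\delta\dv\nabla_xH_\delta u .
\end{gathered}
\end{equation}

\section{The stochastic Vlasov-Poisson system in It\^o form}
Given $\sigma>0$ and $0<\alpha\le\frac14$, define
\[
q(h)=\sigma^2\jb{h}^{-3-2\alpha},\qquad \Pi_h=\frac{h\otimes h}{|h|^2},\qquad
\cC(x)=\int_{\R^3}e^{ih\cdot x}q(h)\Pi_h\,dh .
\]
Then $\cC(0)=2\kappa\,\mathrm{Id}$ for some $\kappa\in(0,\infty)$, and the
operator norm of $\cC(x)$ is at most $2\kappa$. The Hilbert space $\cH$ with
reproducing kernel $\cC$ consists of the curl free fields in
$H^{3/2+\alpha}(\R^3;\R^3)$, with norm
$|\xi|_\cH^2=(2\pi)^{-6}\int|\hat\xi|^2q^{-1}dk$. We fix an orthonormal basis
$\{\xi_n\}$ of $\cH$ with each $\hat\xi_n$ compactly supported. Then
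$\sum_n\xi_n(x)\otimes\xi_n(y)=\cC(x-y)$. Consequently, for
$U\in L^2(\R^3;\C^3)$ and a.e.\ $k$,
\begin{equation}\label{closure}
\sum_n\big|\widehat{\xi_n\cdot U}(k)\big|^2=\int q(h)\,|\Pi_h\hat U(k-h)|^2\,dh .
\end{equation}
This follows by expanding the square if $U\in L^1\cap L^2$, and by density in
general. We also have
\begin{equation}\label{CM}
|J_NE[u]|_\cH^2\lesssim\int_{|k|\le N}
\frac{\jb{k}^{3+2\alpha}}{|k|^2}\,|\widehat{\rho[u]}(k)|^2dk
\le C_N\|u\|_{L^1}^2 .
\end{equation}

The noise is $W=\sum_n\xi_nW^n$, where the $W^n$ are independent Brownian
motions on a space $(\Omega,\{\mathcal F_t\},P)$ satisfying the usual
conditions. We identify $W$ with the sequence $\{W^n\}$. For an $\cH$-valued
process $b$, the symbol $W+\int b$ stands for the sequence
$W^n_t+\int_0^t(b_s,\xi_n)_\cH\,ds$.

Since $\xi_n$ does not depend on $v$, the It\^o correction is
$\frac12\sum_n(\xi_n\cdot\nabla_v)^2=\kappa\Delta_v$. So we consider the equation
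\begin{equation}\label{ito}
df+[v\cdot\nabla_xf+b\cdot\nabla_vf]\,dt+\sum_n\xi_n\cdot\nabla_vf\,dW^n
=\kappa\Delta_vf\,dt ,
\end{equation}
where either $b=b_t(x)$ is bounded and progressively measurable, or $b=E[f]$.
In the formal balance of the $L^2$ norm, the Laplacian is exactly cancelled by
the quadratic variation.

\begin{definition}
A finite energy solution of \eqref{ito} is an adapted process $f\ge0$ with
weakly continuous paths in $L^2(\R^6)$, such that a.s.
\[
\sup_{t\le T}\big(\|f_t\|_\infty+\cE(f_t)\big)<\infty
\]
and, for every $\phi\in C_c^\infty(\R^6)$, a.s.\ for all $t\le T$,
\[
\begin{split}
(f_t,\phi)=(f_0,\phi)&+\int_0^t(f_s,v\cdot\nabla_x\phi+b_s\cdot\nabla_v\phi
+\kappa\Delta_v\phi)\,ds\\
&+\sum_n\int_0^t(f_s,\xi_n\cdot\nabla_v\phi)\,dW^n_s .
\end{split}
\]
A finite energy weak solution of \eqref{SVP} consists of a filtered probability
space, a noise $W$ on it and a finite energy solution of \eqref{ito} with
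$b=E[f]$.
\end{definition}

The stochastic integral is well defined because
\begin{equation}\label{bracket}
\sum_n(f,\xi_n\cdot\nabla_v\phi)^2\le2\kappa\,(f,|\nabla_v\phi|)^2 .
\end{equation}
Take $\phi=\chi(x/R')\chi(v/R)$, and let first $R'\to\infty$ and then
$R\to\infty$. Using \eqref{static} and \eqref{bracket}, we find that every
finite energy solution has constant mass $m_0=\|f_0\|_{L^1}$. If $b$ is bounded,
the same argument with $\jb{v}^2\phi$ gives
\begin{equation}\label{kinetic}
d\cE(f_t)=[\,2(f_t,b_t\cdot v)+6\kappa m_0]\,dt+2\sum_n(f_t,\xi_n\cdot v)\,dW^n .
\end{equation}

\section{The linear model}
Dropping the self-consistent field, we get
\begin{equation}\label{lin}
df+v\cdot\nabla_xf\,dt+\sum_n\xi_n\cdot\nabla_vf\,dW^n=\kappa\Delta_vf\,dt .
\end{equation}
Throughout this section the probability space and $W$ are given. Let $\cB$ be
the set of functions with $0\le f\le\|f_0\|_\infty$ and $\|f\|_{L^1}\le m_0$. It
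is convex, and it is compact and metrizable for the weak topology of $L^2$.

\subsection{Existence of a strong solution}
\begin{thm}\label{linex}
Equation \eqref{lin} has a finite energy solution which takes values in $\cB$
and is adapted to the augmented filtration of $W$.
\end{thm}
\begin{proof}
The system $dx_t=v_t\,dt$, $dv_t=\sum_{n\le l}\xi_n(x_t)\,dW^n$ generates a flow
of volume preserving diffeomorphisms. The image $f^l$ of $f_0$ under this flow
takes values in $\cB$, and $\E\,\cE(f^l_t)\le\cE(f_0)+6\kappa m_0t$. It solves
\eqref{lin} with the sum restricted to $n\le l$ and with
$\frac12\sum_{n\le l}(\xi_n\cdot\nabla_v)^2$ in place of $\kappa\Delta_v$.

A subsequence of $f^l$ converges weakly in $L^2(\Omega\times[0,T];L^2)$ to a
progressively measurable $f$. By convexity, $f\in\cB$ a.e.\ and
$\E\int_0^T\cE(f_t)dt<\infty$. Each term of the weak formulation is a bounded
linear function of $f^l$, and $\sum_{n>l}|\xi_n(x)|^2\to0$ pointwise and
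boundedly. Therefore $f$ satisfies the weak formulation for a.e.\ $t$, and it
has a version in $C([0,T];\cB)$ which satisfies it for all $t$. The cutoff
argument leading to \eqref{kinetic} needs only $\int_0^T\cE(f_t)dt<\infty$.
Hence $\cE(f_t)$ is a.s.\ continuous, and so bounded.
\end{proof}

\subsection{The second moments}
By \eqref{closure}, the second moments of the Fourier components obey a closed
equation, in which the noise moves the frequency $k$ to $k+h$ at a rate
proportional to $q(h)$. We first find a strict supersolution for these jumps.
For $K\ge1$ let
\[
a(k)=\jb{k/K}^{-5/2}.
\]

\begin{prp}\label{super}
There is an absolute constant $\alpha_0\in(0,\frac1{2000}]$ such that, for
$\alpha\le\alpha_0$, $K\ge1$, $k\in\R^3$ and $e\in\C^3$,
\[
\int q(h)\,[a(k)-a(k+h)]\,|\Pi_he|^2dh\ \ge\
\sigma^2K^{-2\alpha}\jb{k/K}^{-3}|e|^2 .
\]
\end{prp}
\begin{proof}
We may take $\sigma=|e|=1$. Set $\Lambda=(K^2+|k|^2)^{1/2}$, so that
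$a(k)=(K/\Lambda)^{5/2}$. In this proof $c$ and $C$ are absolute constants,
valid for all $\alpha\le\frac14$.

For $|h|\le\Lambda/2$ we have $|a(k+h)-a(k)|\le Ca(k)|h|/\Lambda$, so this
region contributes at least $-C\Lambda^{-2\alpha}a(k)$. The region
$\Lambda/2<|h|\le4\Lambda$ contributes at least
\[
-C\Lambda^{-3-2\alpha}\int_{|k'|\le5\Lambda}(K/|k'|)^{5/2}dk'
\ge-C\Lambda^{-2\alpha}a(k).
\]
For $|h|>4\Lambda$ we have $a(k+h)\le a(k)/2$. The mean of $|\Pi_he|^2$ on a
sphere is $\frac13$, so this region contributes at least
$c\,\alpha^{-1}\Lambda^{-2\alpha}a(k)$. For small $\alpha$ the total exceeds
$\Lambda^{-2\alpha}a(k)\ge K^{-2\alpha}\jb{k/K}^{-3}$.
\end{proof}

\emph{From now on we assume $0<\alpha\le\alpha_0$.} We shall need estimates for
the linear equation with a drift and sources,
\begin{equation}\label{gen}
\begin{split}
du+[v\cdot\nabla_xu+b\cdot\nabla_vu-\kappa\Delta_vu]\,dt
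&+\sum_n\xi_n\cdot\nabla_vu\,dW^n\\
&=[\dv S+Z]\,dt .
\end{split}
\end{equation}
It is meant in the sense of distributions on $[0,\tau]$, where $\tau\le T$ is a
stopping time. The datum $u_0$ is deterministic and all the processes are
progressively measurable. We assume that $\hat b_t$ is supported in $|k|\le N$
and that, a.s.,
\begin{itemize}
\item $|b|_A$ and $\|D_v^ju\|_*$, $j=0,1,2$, are bounded on $[0,\tau]$;
\item $\|Z\|_*\in L^1(0,\tau)$;
\item $\jb{v}S$ and $\jb{v}\dv S$ belong to $L^2(0,\tau;L^2_vH^{-1}_x)$.
\end{itemize}
For $K\ge N$ and $L\ge1$ we set $w(v)=\jb{v/L}$, so that $w\le\jb{v}\le Lw$, and
\[
[u]_\beta^2=(2\pi)^{-3}\iint w(v)^2\jb{k/K}^{-\beta}|\hat u(k,v)|^2\,dk\,dv .
\]

\begin{prp}\label{energy}
The process $Y_t=[u_t]_{5/2}^2$ is continuous and
\[
\E Y_\tau+K^{-2\alpha}\,\E\int_0^\tau[\nabla_vu]_3^2\,dt
\lesssim\|u_0\|_*^2+\E\int_0^\tau I\,dt,
\]
where
\[
I=K^{2\alpha}[S]_2^2+\|Z\|_*\|u\|_*
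+\big(K^{2\alpha-2}N^2+L^{-4}\big)|b|_A^2\|u\|_*^2 .
\]
\end{prp}
\begin{proof}
Let $\cA$ be the multiplier $a(k)$, so that $Y=(w^2\cA u,u)$. Since
$\jb{k}a(k)^{1/2}$ is bounded, $\cA^{1/2}u$ is an It\^o process in $L^2(\R^6)$.
We apply the It\^o formula with the weight $\min(w^2,R)$. The term
$v\cdot\nabla_x$ is multiplication by $ik\cdot v$ and gives no contribution. In
the other terms we can let $R\to\infty$ by our assumptions. We obtain
\[
\begin{split}
dY={}&2(w^2\cA u,\kappa\Delta_vu-b\cdot\nabla_vu+\dv S+Z)\,dt\\
&+\sum_n[\xi_n\cdot\nabla_vu]_{5/2}^2\,dt+d\mathcal M
\end{split}
\]
with a continuous local martingale $\mathcal M$.

We use \eqref{closure} and the identity $2\kappa|e|^2=\int q(h)|\Pi_he|^2dh$.
The Laplacian and the quadratic variation add up to
\[
\kappa\big((\Delta w^2)\cA u,u\big)-(2\pi)^{-3}\!\iiint
w^2q(h)[a(k)-a(k+h)]\,|\Pi_h\nabla_v\hat u(k,v)|^2dh\,dk\,dv .
\]
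By Proposition \ref{super} this is at most
$6\kappa Y-\sigma^2K^{-2\alpha}[\nabla_vu]_3^2$.

For the sources, an integration by parts and the bound $|\nabla w^2|\le w^2$ give
\[
|(w^2\cA u,\dv S+Z)|\le\big([\nabla_vu]_3+Y^{1/2}\big)[S]_2+\|Z\|_*\|u\|_* .
\]
For the drift, an integration by parts in $v$ and the symmetry of $\cA$ give
\[
2(w^2\cA u,b\cdot\nabla_vu)
=\big(w^2\nabla_vu,\;b\,\cA u-\cA(bu)\big)-\big(u\,b\cdot\nabla w^2,\cA u\big).
\]
If $|k-k'|\le N\le K$, then $|a(k')-a(k)|\lesssim NK^{-1}a(k)$. Hence the
Fourier transform of $b\,\cA u-\cA(bu)$ is bounded by a constant times
$NK^{-1}a\,(|\hat b|*|\hat u|)$. Since $a^2\le\jb{k/K}^{-3}$ and
$|\nabla w^2|=2|v|L^{-2}$, we get
\[
|(w^2\cA u,b\cdot\nabla_vu)|\lesssim
\big(NK^{-1}[\nabla_vu]_3+L^{-2}Y^{1/2}\big)|b|_A\|u\|_* .
\]
Young's inequality now yields
\[
dY+\tfrac12\sigma^2K^{-2\alpha}[\nabla_vu]_3^2\,dt\le C(Y+I)\,dt+d\mathcal M .
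\]
To conclude, multiply by $e^{-Ct}$, localize, and use Fatou's lemma.
\end{proof}

\subsection{Pathwise uniqueness}
\begin{thm}\label{linun}
Two finite energy solutions of \eqref{lin} with the same noise and the same
initial datum coincide a.s.
\end{thm}
\begin{proof}
Let $g$ be their difference and let $\tau=T\wedge\inf\{t:\|g_t\|_*>M\}$. By
\eqref{heat}, $u=H_\delta g$ solves \eqref{gen} with $u_0=0$, $b=0$, $Z=0$ and
$S=-2\delta\nabla_xu$. Proposition \ref{energy} with $N=K=L=1$ gives
$\E[H_\delta g_{t\wedge\tau}]_{5/2}^2\lesssim\delta^2$. Now let $\delta\to0$ and
then $M\to\infty$.
\end{proof}

Apply Theorem \ref{linex} on the canonical space of the noise. Together with
Theorem \ref{linun}, it provides a Borel map $\Phi$, with values in
$C([0,T];\cB)$, such that on any filtered space the solution of \eqref{lin} is
$\Phi(W)$.

\subsection{The velocity averages}
The next estimate turns regularity in $v$ into half a derivative in $x$ for the
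density.

\begin{prp}\label{aver}
Let $u$ be as in Proposition \ref{energy}, with $\cE(u_t)<\infty$. Then
\[
\begin{split}
\E\int_0^\tau\!\!\int_{|k|\le N}|k|\,&|\widehat{\rho[u]}|^2dk\,dt\lesssim
N^\alpha L^2\,\E\int_0^\tau\big([\nabla_vu]_3^2+[S]_2^2+|b|_A^2Y\big)dt\\
&+N^\alpha\|u_0\|_*^2
+\E\int_0^\tau\big(N^\alpha\|Z\|_*\|u\|_*+N^{-4}\cE(u)^2\big)dt .
\end{split}
\]
\end{prp}
\begin{proof}
Denote by $\check u(k,\eta)$ the Fourier transform in both variables. Put
$F=S-bu$ and $\Gamma_n=\xi_n\cdot\nabla_vu$. In $L^2(\{|k|\le N\}\times\R^3)$ we have
\[
d\check u=[\,k\cdot\nabla_\eta\check u-\kappa|\eta|^2\check u
+i\eta\cdot\check F+\check Z\,]\,dt-\sum_n\check\Gamma_n\,dW^n .
\]
Let $G$ be the centered Gaussian density on $\R^3$ with covariance
$N^{-4}\mathrm{Id}$, and let
\[
\pi(k,\eta)=\int_0^\infty G\Big(\eta-\theta\frac{k}{|k|}\Big)d\theta,
\qquad\text{so that}\qquad k\cdot\nabla_\eta\pi=|k|\,G(\eta).
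\]
We apply the It\^o formula to $\iint\pi|\check u|^2$, where all integrals are
over $|k|\le N$, $\eta\in\R^3$. We integrate the transport term by parts and use
$2|\eta||\check F||\check u|-2\kappa|\eta|^2|\check u|^2\le|\check F|^2/(2\kappa)$.
After localization,
\begin{equation}\label{trace}
\begin{split}
\E\int_0^\tau\!\!\iint|k|\,G\,|\check u|^2\le{}&\iint\pi|\check u_0|^2\\
&+\E\int_0^\tau\!\!\iint\pi\Big(\frac{|\check F|^2}{2\kappa}
+2|\check Z||\check u|+\sum_n|\check\Gamma_n|^2\Big).
\end{split}
\end{equation}

The function $\pi(k,\cdot)$ is bounded by the marginal of $G$ on the plane
$k^\perp$. If $r$ is the exponent conjugate to $4/\alpha$, this marginal has
norm $\asymp N^\alpha$ in $L^r(\R^2)$. On each plane orthogonal to $k$ we use
H\"older's inequality and the embedding $H^1(\R^2)\subset L^{8/\alpha}(\R^2)$.
For any $U=U(x,v)$ this gives
\[
\int\pi(k,\eta)|\check U(k,\eta)|^2d\eta
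\lesssim N^\alpha\int\jb{v}^2|\hat U(k,v)|^2dv .
\]
We apply this to each term on the right of \eqref{trace}, after the
Cauchy-Schwarz inequality for the term with $Z$. Since $N\le K$,
\[
\int_{|k|\le N}\int\jb{v}^2|\hat F|^2dv\,dk\lesssim L^2\big([S]_2^2+|b|_A^2Y\big).
\]
Moreover $\int_{|k|\le N}q(k-k')\,dk\lesssim\jb{k'/K}^{-3}$, so by \eqref{closure}
\[
\sum_n\int_{|k|\le N}\int\jb{v}^2|\hat\Gamma_n|^2dv\,dk\lesssim L^2[\nabla_vu]_3^2 .
\]

It remains to recover $\widehat{\rho[u]}(k)=\check u(k,0)$ from the left side of
\eqref{trace}. Since $\int Ge^{-i\eta\cdot v}d\eta=e^{-|v|^2/(2N^4)}$, we have
$|\check u(k,0)-\int G\check u\,d\eta|\le N^{-4}\cE(u)$. By Jensen's inequality,
\[
|\widehat{\rho[u]}(k)|^2\le2\int G|\check u|^2d\eta+2N^{-8}\cE(u)^2 .
\]
Multiplying by $|k|$ and integrating over $|k|\le N$ ends the proof.
\end{proof}

\section{The nonlinear model}
We shall use the Girsanov theorem in the following form. Let $b$ be
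progressively measurable and bounded in $\cH$ by a deterministic constant. Then
$W+\int b$ is a sequence of independent Brownian motions under the equivalent
probability $P^b$ given by
\begin{equation}\label{gir}
\frac{dP^b}{dP}=\exp\Big(-\sum_n\int_0^T(b_t,\xi_n)_\cH\,dW^n_t
-\frac12\int_0^T|b_t|_\cH^2\,dt\Big).
\end{equation}
Equation \eqref{ito} is equation \eqref{lin} driven by $W+\int b$. Hence, for
such $b$, its unique finite energy solution is $\Phi(W+\int b)$.

\subsection{The truncated system}
By the \emph{truncated system} we mean \eqref{ito} with $b=J_NE[f]$. Here the
argument of \cite{BBF} applies directly.

\begin{prp}\label{trunc}
The truncated system has a finite energy weak solution. The law $\mu_N$ of
$(f,W)$ is the same for all such solutions.
\end{prp}
\begin{proof}
By \eqref{CM} and conservation of mass, the drift is bounded in $\cH$. For
existence, take a noise $B$, set $f=\Phi(B)$ and $W=B-\int J_NE[f]$, and change
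the measure so that $W$ becomes a noise. Conversely, given a solution, set
$b=J_NE[f]$ and $B=W+\int b$. Then $B$ is a noise under $P^b$ and $f=\Phi(B)$.
Thus $f$, $W$ and $dP/dP^b$ are fixed measurable functions of $B$, and this
determines the law of $(f,W)$ under $P$.
\end{proof}

\subsection{Estimates of the self-consistent field}
In this subsection and in the next one, $f$ is an arbitrary finite energy weak
solution of \eqref{SVP} and $E=E[f]$. For $M>\|f_0\|_\infty+\cE(f_0)$ define the
stopping time
\[
\tau=T\wedge\inf\{t:\ \|f_t\|_\infty+\cE(f_t)>M\}.
\]
Then $P(\tau=T)\to1$ as $M\to\infty$. By weak lower semicontinuity, the bounds
of Section 2 hold on the closed interval $[0,\tau]$. For a nonnegative process
$U=U_t(x,v)$ we abbreviate
\[
\mathbf I(U)=\E\int_0^\tau\!\!\iint U_t\,f_t\,dx\,dv\,dt .
\]
The bounds at fixed time give only
$\mathbf I(|E_\lambda|^2\jb{v}^2)\lesssim\lambda^{8/5}$. We can do much better,
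because two particles with a large relative velocity stay close for a short time.

\begin{prp}\label{pairs}
For every $\lambda$,
\begin{equation}\label{pairs1}
\mathbf I\big(|E_\lambda|^2\jb{v}^2\big)\lesssim\lambda^\alpha ,
\end{equation}
\begin{equation}\label{pairs2}
\mathbf I\big(|E_\lambda|^2\jb{v}^2\,
1_{\{|E_\lambda|\le\lambda^{2/3},\ \jb{v}\ge\lambda^{16/27}\}}\big)
\lesssim\lambda^{\alpha-1/27}.
\end{equation}
\end{prp}
\begin{proof}
The case $\lambda=1$ is clear. For $\lambda\ge2$ set
\[
V=\lambda^{3/5},\qquad p_0=\lambda^{3/10},\qquad
\vartheta_V(v)=\min(\jb{v},V),\qquad
\omega(v)=\frac{\jb{v}^2}{\jb{v/V}} .
\]
Notice that $\omega\asymp\jb{v}\vartheta_V$. Define
\[
\Theta_\lambda(x,v)=\lambda\,\omega(v)\iint_{|v-v'|>p_0}
\frac{\omega(v')\,|v-v'|}{\jb{\lambda(x-y)}^3}\,f(y,v')\,dy\,dv' .
\]

\emph{Step 1: a pointwise bound.} We claim that on $[0,\tau]$, for all $x,v$,
\begin{equation}\label{point}
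|E_\lambda(x)|^2\jb{v}^2\lesssim\lambda^{-1/5}\jb{v}^2+\Theta_\lambda(x,v)
\min\Big(1,\frac{(\lambda|E_\lambda(x)|)^{1/3}}{\vartheta_V(v)}\Big).
\end{equation}
Write $\rho(y)=\int f(y,v')dv'$ in the first bound of \eqref{blocks}. Since
$f\le M$, the velocities with $\min(|v'|,|v-v'|)\le p$ contribute at most
$C_1p^3/\lambda$. Choose $p$ such that $C_1p^3/\lambda=|E_\lambda(x)|/2$. By
\eqref{blocks} with $r=\infty$ we have $p\lesssim V$. If $p<p_0$, then
$|E_\lambda(x)|^2\lesssim\lambda^{-1/5}$ and \eqref{point} holds.

Let $p\ge p_0$. The remaining velocities satisfy $|v'|>p$ and $|v-v'|>p$. For
them $\omega(v')\gtrsim p^2$, and
\begin{equation}\label{lower}
\omega(v)\,\omega(v')\,|v-v'|\gtrsim\jb{v}^2p^2\max(p,\vartheta_V(v)).
\end{equation}
Indeed, if $\jb{v}\le4p$, then $\omega(v)\asymp\jb{v}^2$ and \eqref{lower} is
immediate. If $\jb{v}>4p$, then $\vartheta_V(v)\gtrsim p$ and there are two
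cases. When $|v-v'|\ge|v|/2$, the left side of \eqref{lower} is
$\gtrsim\jb{v}^2\vartheta_V(v)\,p^2$. When $|v'|\ge|v|/2$, it is
$\gtrsim\jb{v}^2\vartheta_V(v)^2p$. This proves \eqref{lower}, which gives
\[
|E_\lambda(x)|\lesssim
\frac{\lambda\,\Theta_\lambda(x,v)}{\jb{v}^2p^2\max(p,\vartheta_V(v))}.
\]
Multiplying by $|E_\lambda(x)|\asymp p^3/\lambda$ we obtain \eqref{point}.

\emph{Step 2: an interaction functional.} We claim that
\begin{equation}\label{mor}
\mathbf I(\Theta_\lambda)\lesssim
1+\mathbf I(|E|\vartheta_V)+p_0^{-1}\,\mathbf I(|E|\vartheta_V^2).
\end{equation}
For $\Xi=\Xi(x,v,y,v')$ in $C_c^\infty(\R^{12})$ we have
\begin{equation}\label{two}
\E\int\Xi\,f_\tau\otimes f_\tau-\int\Xi\,f_0\otimes f_0
=\E\int_0^\tau\!\!\int(\mathcal L\Xi)\,f_t\otimes f_t\,dt,
\end{equation}
where
\[
\begin{split}
\mathcal L={}&v\cdot\nabla_x+v'\cdot\nabla_y+E(x)\cdot\nabla_v+E(y)\cdot\nabla_{v'}\\
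&+\kappa\Delta_v+\kappa\Delta_{v'}+\nabla_v\cdot\cC(x-y)\nabla_{v'} .
\end{split}
\]
For tensor products this is the It\^o product rule, and the general case follows
by density. We want to use the symmetric function
\[
\Xi=\omega(v)\,\omega(v')\,
\frac{v-v'}{(p_0^2+|v-v'|^2)^{1/2}}\cdot\frac{\lambda(x-y)}{\jb{\lambda(x-y)}} .
\]
The Jacobian matrix of $z\mapsto z/\jb{z}$ is at least $\jb{z}^{-3}\mathrm{Id}$.
Therefore the two transport terms contribute at least
$c\,\mathbf I(\Theta_\lambda)$ to the right side of \eqref{two}.

The function $\Xi$ and its second derivatives in $(v,v')$ are
$\lesssim\jb{v}^2\jb{v'}^2$. So the left side of \eqref{two} and the second
order terms are $\lesssim1$ in absolute value.

For the force terms we use
\[
|\nabla_v\Xi|\lesssim\omega(v)\,\omega(v')\Big(\frac1{\jb{v}}+\frac1{p_0+|v-v'|}\Big).
\]
If $|v'|\le|v|/2$, then $p_0+|v-v'|\gtrsim\jb{v}$. If $|v'|>|v|/2$, then
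$\omega(v')\lesssim\jb{v'}^2\vartheta_V(v)/\jb{v}$. In both cases
\[
|\nabla_v\Xi|\lesssim\big(\vartheta_V(v)+p_0^{-1}\vartheta_V(v)^2\big)\jb{v'}^2 .
\]
By symmetry, the force terms are thus controlled by the last two terms of
\eqref{mor}, which are finite by \eqref{static}.

To justify this choice of $\Xi$, multiply it by
$\chi(x/R)\chi(y/R)\chi(v/R)\chi(v'/R)$. The upper bounds above hold uniformly
in $R\ge1$. Since $\omega\lesssim V\jb{v}$, the transport terms are bounded by
$C_\lambda\jb{v}^2\jb{v'}^2$. Hence \eqref{two} passes to the limit
$R\to\infty$ by dominated convergence, and \eqref{mor} is proved.

\emph{Step 3: iteration.} Suppose that, for some $0<j\le\frac43$,
\begin{equation}\label{hyp}
\mathbf I(|E|\vartheta_R^2)\lesssim R^{\,j}\qquad\text{for all }R\ge1 .
\end{equation}
By \eqref{static} we have $\mathbf I(|E|\vartheta_R^{2/3})\lesssim1$. This shows
that \eqref{hyp} holds for $j=\frac43$. By H\"older's inequality it also gives
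$\mathbf I(|E|\vartheta_R)\lesssim R^{j/4}$. Then \eqref{mor} yields
\begin{equation}\label{theta}
\mathbf I(\Theta_\lambda)\lesssim
1+\lambda^{3j/20}+\lambda^{3j/5-3/10}\lesssim\lambda^{3j/8},
\end{equation}
where we used $j\le\frac43$. By \eqref{point}, also
$\mathbf I(|E_\lambda|^2\jb{v}^2)\lesssim\lambda^{3j/8}$. We use this bound and
the Cauchy-Schwarz inequality for $\lambda\le R^5$, and \eqref{blocks} with
$r=\frac52$ for $\lambda>R^5$:
\[
\mathbf I(|E|\vartheta_R^2)\lesssim\sum_{\lambda\le R^5}\lambda^{3j/16}
+R^2\sum_{\lambda>R^5}\lambda^{-2/5}\lesssim R^{15j/16}.
\]
So \eqref{hyp} holds with $\frac{15}{16}j$ in place of $j$. After finitely many
iterations, \eqref{theta} becomes
$\mathbf I(\Theta_\lambda)\lesssim\lambda^\alpha$.

Now \eqref{pairs1} follows from \eqref{point}. So does \eqref{pairs2}: since
$\frac{16}{27}<\frac35$, on the set considered there the minimum in
\eqref{point} is at most $\lambda^{5/9-16/27}=\lambda^{-1/27}$.
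\end{proof}

We can now regard the nonlinear term as a source in the linear equation.

\begin{prp}\label{field}
For every $N$ we have
\begin{equation}\label{low}
\E\int_0^\tau|J_NE|_A^2\,dt\lesssim N^{5\alpha}.
\end{equation}
Moreover, on $[0,\tau]$ we can write $E-J_NE=E'+E''$, with progressively
measurable fields such that
\begin{equation}\label{high}
\E\int_0^\tau\|E'f\|_*^2\,dt\lesssim N^{5\alpha-1/27},\qquad
\E\int_0^\tau\|E''\|_\infty\,dt\lesssim N^{5\alpha-2/3}.
\end{equation}
\end{prp}
\begin{proof}
Take $K=N$, $L=1$ and $\delta=1/N$. Then $u=H_\delta f$ solves \eqref{gen} with
$b=0$, $Z=0$ and $S=-Eu-2\delta\nabla_xu$. Since
$L^{6/5}(\R^3)\subset H^{-1}(\R^3)$, for any field $F=F(x)$ we have
$[Fu]_2\lesssim N\|F\|_3\|u\|_*$, and likewise with $\nabla_vu$ in place of $u$.
In particular $S$ satisfies the assumptions of Section 4.2. By \eqref{blocks},
$\|E-J_{N^5}E\|_3\lesssim N^{-1}$. Hence
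\[
[S]_2\lesssim1+\sum_{\lambda\le N^5}\|E_\lambda f\|_* .
\]
The iteration in the previous proof can be continued, so \eqref{pairs1} also
holds with exponent $\alpha/10$. Thus
$\E\int_0^\tau[S]_2^2\,dt\lesssim N^{\alpha/2}$, and Proposition \ref{energy}
gives $\E\int_0^\tau[\nabla_vu]_3^2\,dt\lesssim N^{9\alpha/2}$. Similarly,
Proposition \ref{aver} holds with $N^{\alpha/2}$ in place of $N^\alpha$, on
replacing $4/\alpha$ by $8/\alpha$ in its proof. We obtain
\[
\E\int_0^\tau\!\!\int_{|k|\le N}|k|\,|\hat\rho|^2\,dk\,dt\lesssim N^{5\alpha}.
\]
For $\lambda\ge2$, $\hat E_\lambda$ is supported in
$\lambda/4\le|k|\le\lambda$. By the Cauchy-Schwarz inequality and the
Plancherel identity,
\begin{equation}\label{reg}
\E\int_0^\tau\big(|E_\lambda|_A^2+\lambda^3\|E_\lambda\|_2^2\big)dt
\lesssim\lambda^{5\alpha}.
\end{equation}
Summing over $\lambda\le N$ by Minkowski's inequality we get \eqref{low}.

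Set $E'_\lambda=E_\lambda$ at the times when
$\|E_\lambda\|_\infty\le\lambda^{2/3}$, and $E'_\lambda=0$ otherwise. Set
$E''_\lambda=E_\lambda-E'_\lambda$. Let $E'$ and $E''$ be the sums of these
fields over $\lambda>N$, which converge in $L^3$ by \eqref{blocks}. Since
$\|E''_\lambda\|_\infty\le\lambda^{-2/3}|E_\lambda|_A^2$, the second bound in
\eqref{high} follows from \eqref{reg}.

For the first bound, we have $f\le M$ and therefore
\[
\iint_{\jb{v}<\lambda^{16/27}}|E_\lambda|^2\jb{v}^2f^2\,dx\,dv
\lesssim\lambda^{80/27}\|E_\lambda\|_2^2 .
\]
The other velocities are covered by \eqref{pairs2}. With \eqref{reg} this gives
$\E\int_0^\tau\|E'_\lambda f\|_*^2dt\lesssim\lambda^{5\alpha-1/27}$. The exponent
is negative, so we can sum over $\lambda>N$ by Minkowski's inequality.
\end{proof}

\subsection{Comparison with the linear model}
On the probability space of $f$, define on the whole of $[0,T]$
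\[
b=J_NE[f],\qquad f^N=\Phi\Big(W+\int b\Big),\qquad \zeta^N=J_NE[f-f^N].
\]
By \eqref{CM}, $b$ and $\zeta^N$ are bounded in $\cH$ by deterministic
constants. The process $f^N$ solves \eqref{ito} with the drift $b$.

\begin{prp}\label{comp}
For every $\phi\in C_c^\infty(\R^6)$, as $N\to\infty$,
\[
\sup_{t\le T}|(f_t-f^N_t,\phi)|\to0\quad\text{and}\quad
\int_0^T|\zeta^N_t|_\cH^2\,dt\to0\qquad\text{in probability.}
\]
\end{prp}
\begin{proof}
It is enough to prove both limits on $[0,\tau]$, for fixed $M$. Choose
\[
K=N^{11/10},\qquad L=N^{1/108},\qquad\delta=N^{-6/5}.
\]
Let $g=f-f^N$. By \eqref{heat}, $u=H_\delta g$ solves \eqref{gen} on $[0,\tau]$
with $u_0=0$, with the drift $b$ and with
\[
S=-H_\delta(E'f)-2\delta\nabla_xu,\qquad Z=-E''\cdot\nabla_vH_\delta f .
\]
Let $Y=[u]_{5/2}^2$. Let $\tau_N$ be the minimum of $\tau$ and of the first time
at which one of the following inequalities holds:
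\begin{equation}\label{stop}
\int_0^t|b_s|_A^2\,ds\ge N^{6\alpha},\qquad \cE(f^N_t)\ge N^{7\alpha},\qquad
Y_t\ge N^{17\alpha-1/27}.
\end{equation}
The three processes are continuous, and for large $N$ they start below these
thresholds. On $[0,\tau_N]$ we have $\|u\|_*^2+\cE(u)\lesssim N^{7\alpha}$.

We estimate the terms of $I$ in Proposition \ref{energy}. We use \eqref{heat},
\eqref{high}, $[\nabla_xu]_2\le K\|u\|_*$, $K^{2\alpha}\le N^{3\alpha}$ and
$\delta^2K^2=N^2K^{-2}=N^{-1/5}$:
\begin{align*}
\E\int_0^{\tau_N}[S]_2^2\,dt&\lesssim N^{5\alpha-1/27}+N^{7\alpha-1/5},\\
\E\int_0^{\tau_N}\|Z\|_*\|u\|_*\,dt
&\lesssim N^{3/5}N^{5\alpha-2/3}N^{4\alpha}=N^{9\alpha-1/15},\\
\big(K^{2\alpha-2}N^2+L^{-4}\big)\int_0^{\tau_N}|b|_A^2\|u\|_*^2\,dt
&\lesssim N^{16\alpha-1/27}.
\end{align*}
Therefore
\begin{equation}\label{small}
\E Y_{\tau_N}\lesssim N^{16\alpha-1/27},\qquad
\E\int_0^{\tau_N}[\nabla_vu]_3^2\,dt\lesssim N^{19\alpha-1/27}.
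\end{equation}

Next we show that $P(\tau_N<\tau)\to0$. We have
$|(f^N,b\cdot v)|\le|b|_A(m_0\cE(f^N))^{1/2}$. By \eqref{kinetic}, the It\^o
formula for the concave function $\sqrt{1+\cE}$, and \eqref{low},
\[
\E\sqrt{1+\cE(f^N_{\tau_N})}\lesssim1+\E\int_0^\tau|b|_A\,dt\lesssim N^{5\alpha/2}.
\]
By this bound, \eqref{low}, \eqref{small} and Markov's inequality, each
inequality in \eqref{stop} holds at time $\tau_N$ with probability
$\lesssim N^{-\alpha}$. Hence $P(\tau_N<\tau)\to0$.

On $[0,\tau_N]$ we have
\[
|(g,\phi)|\le|(u,\phi)|+|(g,\phi-H_\delta\phi)|\le C_\phi\,(Y^{1/2}+\delta),
\]
and $Y\le N^{17\alpha-1/27}\to0$. This proves the first limit.

For the second one, \eqref{stop} gives
$\int_0^{\tau_N}|b|_A^2Y\,dt\le N^{23\alpha-1/27}$. We insert this and the
bounds above in Proposition \ref{aver}. Since $\rho[u]=\rho[g]$ and
$L^2=N^{1/54}$,
\[
\E\int_0^{\tau_N}\!\!\int_{|k|\le N}|k|\,|\widehat{\rho[g]}|^2dk\,dt
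\lesssim N^{24\alpha-1/54}.
\]
Let $0<\ell<1$, and split the integral in \eqref{CM} at $|k|=\ell$. For
$|k|\le\ell$ we use $|\widehat{\rho[g]}|\le2m_0$. Then, uniformly in $\ell$,
\[
\E\int_0^{\tau_N}|\zeta^N|_\cH^2\,dt\lesssim\ell+\ell^{-3}N^{26\alpha-1/54}.
\]
The exponent is negative because $\alpha\le\frac1{2000}$. We let $N\to\infty$
and then $\ell\to0$.
\end{proof}

\subsection{Uniqueness in law}
We come to the main result.

\begin{thm}\label{main}
Let $\alpha_0$ be the absolute constant of Proposition \ref{super}. Let
$0<\alpha\le\alpha_0$, $\sigma>0$, $\gamma=\pm1$ and $T>0$. For every $f_0$
satisfying \eqref{data}, system \eqref{SVP} has a finite energy weak solution
on $[0,T]$. The law of $(f,W)$ is the same for all finite energy weak
solutions, and it is the limit of the whole sequence $\mu_N$.
\end{thm}
\begin{proof}
Existence is proved in the Appendix, together with the tightness of $\{\mu_N\}$.

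Let $(f,W)$ be any finite energy weak solution, and let $f^N$ and $\zeta^N$ be
as in Section 5.3. The drift in the equation for $f^N$ is
\[
J_NE[f]=J_NE[f^N]+\zeta^N .
\]
Hence $f^N$ solves the truncated system driven by $W+\int\zeta^N$, which is a
noise under $P^{\zeta^N}$. By Proposition \ref{trunc}, the pair
$(f^N,W+\int\zeta^N)$ has law $\mu_N$ under $P^{\zeta^N}$.

By Proposition \ref{comp}, $\int_0^T|\zeta^N|_\cH^2dt\to0$ in $P$-probability.
Then the stochastic integral in \eqref{gir} tends to zero as well, and
$dP^{\zeta^N}/dP\to1$ in probability. These densities have mean one, so they
converge in $L^1(P)$.

Let $\Psi(f,W)$ be a bounded and uniformly continuous function of finitely many
of the variables $(f_t,\phi)$ and $W^n_t$. By Proposition \ref{comp},
$\Psi(f^N,W+\int\zeta^N)\to\Psi(f,W)$ in $P$-probability. Therefore
\[
\int\Psi\,d\mu_N
=\E\Big[\frac{dP^{\zeta^N}}{dP}\,\Psi\Big(f^N,W+\int\zeta^N\Big)\Big]
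\longrightarrow\E\,\Psi(f,W).
\]
The left side does not depend on the solution we started from, and these
functions $\Psi$ determine the law of $(f,W)$.
\end{proof}

\begin{remark}
i) The noise does not have to be curl free. The proof is the same if $\Pi_h$ is
replaced by the identity matrix.\\
ii) We have not tried to optimize $\alpha_0$. The theorem says nothing about
spatially smooth noise, about pathwise uniqueness for \eqref{SVP}, or about the
deterministic case $\sigma=0$.
\end{remark}

\section{Appendix}
We prove the existence part of Theorem \ref{main}. The argument is the usual
one; compare \cite{Ars,FL}.

\begin{thm}
The laws $\mu_N$ are tight on $C([0,T];\cB)\times C([0,T];\R)^{\mathbb N}$. Every
limit point is the law of a finite energy weak solution of \eqref{SVP}.
\end{thm}
\begin{proof}
In this proof $f^N$ denotes a solution of the truncated system, with density
$\rho^N$ and current $j^N=\int vf^Ndv$. Test functions independent of $v$,
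justified by a cutoff, give $\partial_t\rho^N+\operatorname{div}j^N=0$. Hence
\[
2\int J_NE[f^N]\cdot j^Ndx=-\gamma\frac{dU}{dt},\qquad
U=\int\rho^NJ_N(-\Delta)^{-1}\rho^Ndx .
\]
By the Hardy-Littlewood-Sobolev inequality and interpolation between $L^1$ and
$L^{5/3}$, we have $0\le U\lesssim\|\rho^N\|_{6/5}^2\lesssim\cE(f^N)^{1/2}$.
The martingale in \eqref{kinetic} has quadratic variation
$\lesssim\int\cE(f^N)dt$. After localization, the Burkholder-Davis-Gundy and
Young inequalities give, for both signs of $\gamma$,
\begin{equation}\label{unif}
\sup_N\E\sup_{t\le T}\cE(f^N_t)<\infty .
\end{equation}

The fields $J_NE[f^N]$ are bounded in $L^1+L^\infty$ by a multiple of $m_0$. So,
for each test function $\phi$, the drift and the diffusion coefficients of
$(f^N,\phi)$ are bounded uniformly in $N$. Since $\cB$ is compact, Kolmogorov's
criterion gives tightness.

Consider a convergent subsequence of $\mu_N$. By \eqref{unif} and Skorokhod's
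theorem, along a further subsequence we may assume that $f^N$, the noises and
the real random variables $\sup_t\cE(f^N_t)$ converge a.s. Call $(f,W)$ the
limit of the first two. Then $\sup_t\cE(f_t)<\infty$ a.s. The independence of
the increments of the noise from the past is preserved in the limit, so $W$ is a
noise for the augmented filtration of $(f,W)$.

Almost surely, for each $t$, the energy bound gives
$\rho^N_t\rightharpoonup\rho[f_t]$ in $L^{5/3}$. By Rellich's theorem and
\eqref{blocks}, $J_NE[f^N_t]\to E[f_t]$ in $L^1_{\rm loc}$. Since $f^N_t\to f_t$
weakly-$*$ in $L^\infty$, the drift terms in the weak formulation converge, and
so do their time integrals by dominated convergence. The integrands
$\{(f^N,\xi_n\cdot\nabla_v\phi)\}_n$ converge a.s.\ in $L^2(0,T;\ell^2)$, because
their squares are dominated by the summable sequence
$C\iint|\xi_n|^2|\nabla_v\phi|^2$. Almost sure convergence of the noises, together
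with this convergence of the adapted integrands, implies convergence in
probability of the stochastic integrals \cite[Lemma 2.1]{DGT}. Thus $(f,W)$
solves \eqref{SVP}.
\end{proof}

\end{document}
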